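\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Borel amenability and three tilings]{Borel amenability, three tilings\\ and Borel boundedness}
\author{Claude}
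\date{Autonomous unpublished manuscript}

\begin{abstract}
Elek and Tim\'ar proved that uniform Borel amenability is equivalent to a randomized form of hyperfiniteness. We replace their random choices by three fixed alternatives: a bounded-degree Borel graph is uniformly Borel amenable if and only if it has a sequence of triples of Borel tilings such that every ball lies in a single tile of some member of the $n$th triple, for all but boundedly many $n$. We deduce that a countable Borel equivalence relation is hyperfinite if and only if it is Borel amenable and Borel bounded. This was previously known for treeable relations. We also show that uniformly Borel amenable graphs are hyperfinite up to a dominating set, and we extend the Connes--Feldman--Weiss theorem from measures to Maharam submeasures. The main tool is a Hardy inequality for Borel maps into two-dimensional complexes.
\end{abstract}
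\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Let $\cE$ be a countable Borel equivalence relation on a standard Borel space $X$. By a \textbf{field} we mean a Borel function $p:\cE\to[0,1]$ such that $p(x):=p(x,\cdot)$ is a probability measure on the class of $x$, for every $x$. We call $\cE$ \textbf{Borel amenable} if it has fields $p_n$ with $\|p_n(x)-p_n(y)\|_1\to0$ for all $(x,y)\in\cE$. We call it \textbf{hyperfinite} if it is the union of an increasing sequence of Borel equivalence relations with finite classes. Hyperfinite relations are Borel amenable, and so are the orbit relations of Borel actions of countable amenable groups. The following problem goes back to Weiss \cite{Weiss} for group actions and to Kechris \cite{Kechris93} in general.

\begin{conjecture}\label{conj}
Every Borel amenable countable Borel equivalence relation is hyperfinite.
\end{conjecture}

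Connes, Feldman and Weiss \cite{CFW} proved this modulo a null set of any given measure. In the Borel setting, positive answers have required geometric hypotheses. They include actions of abelian groups \cite{GJ}, graphs of finite Borel asymptotic dimension and actions of polycyclic groups \cite{CJMST}, and graphs of growth $\exp(O(r^\gamma))$ with $\gamma\approx0.1523$ \cite{GMRS}.

Two recent results are closest to this paper. Elek and Tim\'ar \cite{ET} obtained a \emph{randomized} hyperfinite exhaustion from uniform amenability, with no geometric hypothesis. Naryshkin and Vaccaro \cite{NV} obtained hyperfiniteness for \emph{treeable} relations that are Borel amenable and Borel bounded. We give a deterministic form of the first result and use it to remove treeability from the second.

\subsection{Three tilings instead of a random one}
Let $G$ be a bounded-degree Borel graph on $X$, with path metric $d_G$, closed balls $B_r(x)$ and connectedness relation $\cE_G$. The \textbf{radius} of a field $p$ on $\cE_G$ is the supremum of $d_G(x,y)$ over the pairs with $p(x,y)>0$. Its \textbf{variation} is the supremum of $\|p(x)-p(y)\|_1$ over the edges $xy$. A \textbf{Borel tiling} is the partition into the classes of a Borel equivalence relation whose classes, the tiles, have uniformly bounded diameter.

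\begin{definition}[Uniform Borel amenability \cite{ET}]
The graph $G$ is \textbf{uniformly Borel amenable} if it has fields of finite radius and arbitrarily small variation.
\end{definition}

Examples are the Schreier graphs of arbitrary Borel actions of finitely generated amenable groups, and the graphs of subexponential growth \cite{ET}. By the main theorem of \cite{ET}, $G$ is uniformly Borel amenable exactly when it has a random increasing sequence of Borel tilings in which the $n$th tiling cuts any given edge with probability at most $1/n$. In that construction the number of possible $n$th tilings grows with $n$, and a given outcome may fail on some components. We show that three tilings at each stage are enough to serve every point.

\begin{definition}[Uniform $3$-hyperfiniteness]\label{def3}
The graph $G$ is \textbf{uniformly $3$-hyperfinite} if there are Borel tilings $\cT_n^1,\cT_n^2,\cT_n^3$ ($n\ge1$) and positive integers $M_r$ ($r\ge1$) with the following property. For every $x$ and $r$, and for all but at most $M_r$ values of $n$, the ball $B_r(x)$ is contained in a tile of one of $\cT_n^1,\cT_n^2,\cT_n^3$.
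\end{definition}

With one tiling in place of three, this property would imply hyperfiniteness. Call a field $u$ \textbf{sparse} if each measure $u(x)$ has at most three atoms.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following are equivalent for every Borel graph $G$ of degrees at most $d$.
\begin{enumerate}
\item[(a)] $G$ is uniformly Borel amenable.
\item[(b)] There are sparse fields $u_1,u_2,\dots$, each of finite radius, such that
\[
\sum_{n=1}^\infty\|u_n(x)-u_n(y)\|_1^2\le C\log(2d)\qquad\text{for every edge }xy.
\]
\item[(c)] $G$ is uniformly $3$-hyperfinite.
\end{enumerate}
\end{theorem}

The exceptional indices in (c) must be allowed to depend on the point. If for each $r$ a single $n$ served all balls of radius $r$, then $G$ would have asymptotic dimension at most $2$, whereas the theorem applies to free actions of $\Z\wr\Z$.

\subsection{Borel bounded equivalence relations}
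The following notion of Boykin and Jackson is what we need to handle this dependence.

\begin{definition}[Borel boundedness \cite{BJ}]
Let $\phi:X\to\N^\N$ and $Y\subseteq X$ be Borel. A \textbf{bound} for $\phi$ on $Y$ is a Borel map $b:Y\to\N^\N$ such that, for any $\cE$-equivalent $x,y\in Y$,
\[
\phi(x)(k)\le b(x)(k)=b(y)(k)\qquad\text{for all sufficiently large }k.
\]
The relation $\cE$ is \textbf{Borel bounded} if every Borel $\phi$ has a bound on $X$.
\end{definition}

\begin{theorem}[Characterization of hyperfiniteness]\label{bounded}
A countable Borel equivalence relation is hyperfinite if and only if it is Borel amenable and Borel bounded.
\end{theorem}

No uniformity, degree bound or treeing is assumed here.

\begin{corollary}
The orbit relation of a Borel action of a countable amenable group is hyperfinite if and only if it is Borel bounded.
\end{corollary}

We do not settle Conjecture \ref{conj}. Theorem \ref{bounded} shows that it is equivalent to the Borel boundedness of all Borel amenable relations. At present no countable Borel equivalence relation, amenable or not, is known to fail Borel boundedness (see \cite{NV}), although Thomas \cite{Thomas} showed that such relations exist if Martin's conjecture holds.

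The remaining two theorems assume no boundedness.

\begin{theorem}[Hyperfiniteness up to a dominating set]\label{dominating}
Let $G$ be uniformly Borel amenable. There is a Borel map $\phi:X\to\N^\N$ such that, for every $h\in\N^\N$, the relation $\cE_G$ is hyperfinite on the saturation of
\[
\{x:\phi(x)(k)\le h(k)\text{ for infinitely many }k\}.
\]
\end{theorem}

A \textbf{Maharam submeasure} is a finite, non-negative, monotone and subadditive function $\nu$ on the Borel sets such that $\nu(A_n)\to0$ whenever $A_n$ decreases to $\emptyset$. Talagrand \cite{Talagrand} constructed one whose null sets are not those of any measure.

\begin{theorem}[Connes--Feldman--Weiss for submeasures]\label{submeasure}
Let $\cE$ be Borel amenable and let $\nu$ be a Maharam submeasure on $X$. Then $\cE$ is hyperfinite on an invariant Borel set whose complement is $\nu$-null.
\end{theorem}

To prove Theorem \ref{main} we keep a weight on every edge, and we increase it whenever the current sparse field varies along that edge. A Hardy inequality lets us choose the fields so that the weighted adjacency operator always has norm less than $1$. Then no weight can reach $1$, which gives (b).

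The Hardy inequality is proved in Sections \ref{seccells} and \ref{sechardy}. It is modelled on the energy estimates of Hardt, Kinderlehrer and Lin \cite{HKL} for minimizing maps into simply connected targets, which use an averaged projection in the manner of Federer and Fleming \cite{FF}. We also use the ground state transform and IMS localization from the theory of Schr\"odinger operators. The greedy removal of F\o lner sets goes back to \cite{CFW}, and a different process of repeated local improvement appears in \cite[Proposition 3.1]{ET}. Theorem \ref{main} is proved in Section \ref{secmain} and the other theorems in Section \ref{secbounded}. Section \ref{secquestions} lists some questions.

\section{A Borel packing with soft boundaries}\label{seccells}

In this section and the next, $G$ is uniformly Borel amenable and $W$ is a symmetric Borel function on its edges with $a:=\inf W>0$. We let $Wf(x)=\sum_{y\sim x}W(x,y)f(y)$, and we assume that $\|W\|<1$ as an operator on $\ell^2(X)$, taken with counting measure. Put
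\[
\cQ(f)=\|f\|_2^2-\langle Wf,f\rangle .
\]
A positive function $\psi$ on a component is \textbf{superharmonic} if $W\psi\le\psi$. We would like to choose one such function on each component. The next lemma is a Borel substitute for that choice.

\begin{lemma}\label{weights}
For every $L$ there is a Borel family $(\psi_z)_{z\in X}$, with $\psi_z$ superharmonic on the component of $z$, such that for all $o\in X$ and $x,y,z\in B_L(o)$,
\begin{equation}\label{coherent}
\frac{\psi_z(y)}{\psi_z(x)}\le1.01\,\frac{\psi_o(y)}{\psi_o(x)}.
\end{equation}
\end{lemma}

\begin{proof}
The Green kernel $\Gamma=\sum_{j\ge0}W^j$ is Borel, finite and positive on $\cE_G$, and each $\Gamma(\cdot,v)$ is superharmonic. In particular $a\Gamma(y,v)\le\Gamma(x,v)$ when $x\sim y$. Take a field $p$ of finite radius and variation at most $\zeta$, and set
\[
\psi_z(x)=\prod_v\Gamma(x,v)^{p(z,v)}.
\]
This function is superharmonic by H\"older's inequality. The logarithm of the quotient of the two fractions in \eqref{coherent} is
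\[
\sum_v\bigl(p(z,v)-p(o,v)\bigr)\log\frac{\Gamma(y,v)}{\Gamma(x,v)}\le L\zeta\cdot2L\log(1/a).
\]
Now take $\zeta$ small.
\end{proof}

Fix parameters $K\ge1$, $0<\delta\le1/100$, $0<\eps<1$ and $R_*\in\N$. Then choose, in this order,
\begin{itemize}
\item an integer $r\ge1$ with $(K/(K+\eps))^{r}\le\delta$;
\item a field $p$ of finite radius $R$ with $\|p(x)-p(y)\|_1\le\delta/4$ whenever $d_G(x,y)\le r$;
\item a family $(\psi_z)$ as in Lemma \ref{weights}, for $L=R_*+2R+2r+2$.
\end{itemize}
We will use \eqref{coherent} mostly in the following way. Suppose that $z\in B_L(o)$, and that an inequality holds between two non-negative linear combinations of products $\psi_z(x)\psi_z(y)$ with $x,y\in B_L(o)$. Then it also holds for $\psi_o$, once its larger side is doubled. We call this \emph{changing the base point}.

A \textbf{test function} is a function $f\ge0$ supported in a ball $B_{R_*}(o)$. Given $f$ and $o$, we write $\cQ=\cQ(f)$, $\psi=\psi_o$ and $g=f/\psi$, and all sums run over the component of $o$. For an edge $e=xy$ let
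\[
w(e)=W(x,y)\psi(x)\psi(y),\quad \hat g(e)=\max\{g(x),g(y)\},\quad |\nabla g|(e)=|g(x)-g(y)|.
\]
Since $\sum_{e\ni x}w(e)\le\psi(x)^2$, expanding the squares gives
\begin{equation}\label{ground}
\sum_e w|\nabla g|^2\le\cQ .
\end{equation}

\begin{proposition}\label{cells}
Let $V:X\to[\eps,2]$ be Borel. There is a Borel family of pairwise disjoint sets $U$, called \textbf{cells}, and a Borel choice of centers $z_U$ with $U\subseteq B_{R+r}(z_U)$, such that the following holds. For every test function $f$ there is a function $s:B_{R_*+1}(o)\to[0,1]$, vanishing outside the cells, with
\begin{align}
\sum_xVf^2(1-s)&\le30\delta A+210K\delta^{-3}\cQ,\label{cell1}\\
\sum_ew\hat g^2\bigl(|\nabla s|^2+\chi\bigr)&\le400A/K+800\cQ.\label{cell2}
\end{align}
Here $A=\sum_xVf^2$, and $\chi$ is the indicator of the edges that join two different cells.
\end{proposition}

\begin{proof}
\emph{Step 1: a resolvent.} Let $\theta=K/(K+V)$. Viewing functions as multiplication operators, put
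\[
J=\bigl(K(I-W)+V\bigr)^{-1}V=\sum_{j\ge0}(\theta W)^j(1-\theta).
\]
This is a non-negative Borel kernel, and $VJ$ is symmetric. Superharmonicity gives $(1-\theta)\psi_z\le\psi_z-\theta W\psi_z$. By telescoping, for every $m\ge0$,
\[
\sum_{j\ge m}(\theta W)^j(1-\theta)\psi_z\le(\theta W)^m\psi_z\le\Bigl(\frac K{K+\eps}\Bigr)^m\psi_z .
\]
Thus the kernel $P_z(x,y)=J(x,y)\psi_z(y)/\psi_z(x)$ satisfies
\begin{equation}\label{tail}
P_z(x,X)\le1,\qquad P_z(x,X\setminus B_r(x))\le\delta .
\end{equation}
Here and below, a set in an argument indicates summation over that set. Let $c_z=V\psi_z^2$. Let $\kappa_z(x,y)=c_z(x)P_z(x,y)$ if $d_G(x,y)\le r$, and $\kappa_z(x,y)=0$ otherwise. Then $\kappa_z$ is symmetric, and $\kappa_z(x,y)$ is $\psi_z(x)\psi_z(y)$ times a factor that does not depend on $z$.

\smallskip
\emph{Step 2: the cells.} By \cite{KST}, $X$ has a finite Borel coloring in which distinct points of the same color are more than $2R$ apart. Start with $Y_0=X$ and run through the colors cyclically, infinitely many times. At step $n$, for each $z$ of the current color, choose a set $S\subseteq Y_n\cap B_R(z)$ that minimizes
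\[
\kappa_z(S,Y_n\setminus S)-\delta c_z(S).
\]
Ties are broken by a Borel linear order on the finite sets. If $S$ is nonempty, call it a \emph{piece} with center $z$, and put $n(S)=n$. Remove these pieces from $Y_n$ to get $Y_{n+1}$, and let $Y=\bigcap_nY_n$.

Comparing a piece $S$ with $S\setminus T$ gives
\begin{equation}\label{inward}
\kappa_z(T,Y_{n(S)}\setminus S)\le\kappa_z(T,S\setminus T)+\delta c_z(T)\qquad(T\subseteq S).
\end{equation}
For any $z$, the sets $Y_n$ eventually agree with $Y$ on $B_{R+r}(z)$, and from then on the set chosen at $z$ is empty. Therefore
\begin{equation}\label{remainder}
\delta c_z(T)\le\kappa_z(T,Y\setminus T)\qquad(T\subseteq Y\cap B_R(z)).
\end{equation}
The cells are the nonempty sets
\[
U_S=\{x:P_x(x,S)>0.6\},
\]
where $S$ is a piece, and the center of $U_S$ is that of $S$. By \eqref{tail} the cells are disjoint, and $U_S$ lies within distance $r$ of $S$.

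\smallskip
\emph{Step 3: the function $s$.} Fix a test function and omit the subscript $o$ from $P_o,c_o,\kappa_o$. Put
\[
q_S(x)=P(x,S),\qquad q_*=\sup_Sq_S,\qquad s=\min\{1,(10q_*-7)_+\},
\]
where $q_*=0$ if there are no pieces. For $x\in B_{R_*+1}(o)$, \eqref{coherent} and \eqref{tail} give $|q_S(x)-P_x(x,S)|\le0.02$. So on this ball $s$ vanishes outside the cells, and $q_S>0.58$ on $U_S$. Since $\sum_Sq_S\le1$, some $q_S$ changes by more than $0.1$ along every edge of the ball that joins two different cells. Hence, on the ball,
\begin{equation}\label{sq}
1-s\le5(1-q_*),\qquad|\nabla s|^2+\chi\le200\sum_S|\nabla q_S|^2 .
\end{equation}

\smallskip
\emph{Step 4: proof of \eqref{cell1}.} For the positive operator $D=KV^{-1/2}(I-W)V^{-1/2}$ we have $I-(I+D)^{-1}\le D$. Equivalently, $V-VJ\le K(I-W)$ as quadratic forms. Evaluating at $f$ and discarding the pairs at distance greater than $r$, we get
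\begin{equation}\label{yosida}
\sum_{\{x,y\}}\kappa(x,y)\bigl(g(x)-g(y)\bigr)^2+\sum_xc(x)g(x)^2\bigl(1-P(x,X)\bigr)\le K\cQ .
\end{equation}
Note that $A=\sum cg^2$ and $\kappa(x,X)\le c(x)$. By the Cauchy--Schwarz inequality,
\[
\Lambda:=\sum_{\{x,y\}}\kappa(x,y)\,|g(x)^2-g(y)^2|\le\sqrt{2K\cQ A}.
\]

For each piece that meets the support of $g$, change the base point in \eqref{inward}, take $T=\{x\in S:g(x)^2>t\}$ and integrate over $t>0$. Summing over the pieces gives
\[
\sum_S\sum_{x\in S}g(x)^2\kappa(x,Y_{n(S)}\setminus S)\le2\Lambda+2\delta A .
\]
This sum omits the pairs $(x,y)$ in which $y$ belongs to an earlier piece than $x$, but it includes the reversed pairs. As $g(x)^2\le g(y)^2+|g(x)^2-g(y)^2|$, it follows that
\begin{equation}\label{pieces}
\sum_S\sum_{x\in S}g(x)^2\kappa(x,X\setminus S)\le5\Lambda+4\delta A .
\end{equation}

Next let $h_z(x)=g(x)^2p(x,z)$ for $x\in Y$. This function is supported in $B_R(z)$, and it is zero unless $z\in B_{R_*+R}(o)$. Change the base point in \eqref{remainder} and integrate over the level sets of $h_z$ to get
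\[
\delta\sum_{x\in Y}c(x)h_z(x)\le2\sum_{\{x,y\}\subseteq Y}\kappa(x,y)\,|h_z(x)-h_z(y)| .
\]
If $d_G(x,y)\le r$, then
\[
\sum_z|h_z(x)-h_z(y)|\le|g(x)^2-g(y)^2|+\frac\delta4\min\{g(x)^2,g(y)^2\}.
\]
Summing over $z$, we see that $A_Y=\sum_Ycg^2$ satisfies $\delta A_Y\le2\Lambda+\delta A_Y/2$. Thus $A_Y\le4\Lambda/\delta$.

For $x\in S$, \eqref{tail} gives
\[
c(x)(1-q_*(x))\le c(x)(1-P(x,X))+\kappa(x,X\setminus S)+\delta c(x).
\]
Combining this with \eqref{yosida}, \eqref{pieces} and the bounds on $A_Y$ and $\Lambda$, we obtain
\[
\sum_xcg^2(1-q_*)\le5\delta A+K\cQ+9\Lambda/\delta\le6\delta A+42K\delta^{-3}\cQ .
\]
Now \eqref{cell1} follows from \eqref{sq}.

\smallskip
\emph{Step 5: proof of \eqref{cell2}.} Let $q=q_S$. The function $\psi q=J(\psi\one_S)$ solves $(K(I-W)+V)(\psi q)=V\psi\one_S$. Since $q\ge0$ and $\psi$ is superharmonic, this implies
\[
K\sum_{y\sim x}w(xy)\bigl(q(x)-q(y)\bigr)\le c(x)\one_S(x).
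\]
Multiply by $g(x)^2q(x)$ and sum over $x$. An edge $xy$ with $g(x)\ge g(y)$ contributes $Kw(xy)$ times
\begin{align*}
\bigl(q(x)-q(y)\bigr)\bigl(g(x)^2q(x)-g(y)^2q(y)\bigr)
&\ge\hat g^2|\nabla q|^2-2\hat g\,q(y)|\nabla q||\nabla g|\\
&\ge\tfrac12\hat g^2|\nabla q|^2-2q(y)^2|\nabla g|^2 .
\end{align*}
Now sum over $S$, using $\sum_Sq_S^2\le1$ and \eqref{ground}. The result is
\[
\sum_ew\hat g^2\sum_S|\nabla q_S|^2\le2A/K+4\cQ ,
\]
and \eqref{cell2} follows from \eqref{sq}.
\end{proof}

\section{A Hardy inequality for sparse fields}\label{sechardy}

The number three enters through the following form of the averaged projection of \cite{FF,HKL}.

\begin{lemma}\label{retraction}
There is an absolute constant $C_0\ge1$ with the following property. For every finite set $Z$ there is a random map $\rho$, defined almost surely at each probability measure $v$ on $Z$ with at most seven atoms, such that
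\begin{enumerate}
\item $\rho(v)$ is a probability measure with at most three atoms, all of which are atoms of $v$;
\item $\rho(v)=v$ if $v$ has at most three atoms;
\item $\mathbb E\|\rho(v)-\rho(v')\|_\infty^2\le C_0\|v-v'\|_\infty^2$ for all such $v,v'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $|Z|\ge4$. Let $\xi_i$, $i\in Z$, be independent and uniform in $[1,2]$. Let $\tau$ be the fourth largest of the numbers $\xi_iv_i$, and let $\gamma=\max_i\xi_iv_i-\tau$. Define
\[
\tilde v_i=(v_i-\tau/\xi_i)_+,\qquad\rho(v)=\tilde v/\|\tilde v\|_1 .
\]
Then $\|\tilde v\|_1\ge\gamma/2$, and (1) and (2) hold whenever $\gamma>0$.

We have $\max_i\xi_iv_i\ge1/7$. So if $\gamma\le t\le1/14$, there are four atoms with $v_i\ge1/28$ whose values $\xi_iv_i$ are within $t$ of each other. Given the value at one of them, each of the other three has probability at most $56t$ of being this close. Hence
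\[
\mathbb P(\gamma\le t)\le\tbinom74(56t)^3 .
\]
Thus $\gamma>0$ almost surely, and $\mathbb E\gamma^{-2}$ is bounded by an absolute constant.

Replacing $v$ by $v'$ changes $\tau$ by at most $2\|v-v'\|_\infty$, and so it changes each $\tilde v_i$ by at most $3\|v-v'\|_\infty$. At most six coordinates of $\tilde v$ change. Therefore
\[
\|\rho(v)-\rho(v')\|_1\le\frac{2\|\tilde v-\tilde v'\|_1}{\|\tilde v\|_1}\le\frac{72}\gamma\|v-v'\|_\infty ,
\]
which gives (3).
\end{proof}

For a measure-valued map $u$ and an edge $e=xy$, write $|\nabla u|(e)=\|u(x)-u(y)\|_\infty$. For a field $u$, define the Borel function
\[
V_u(x)=\sum_{y\sim x}W(x,y)\frac{\psi_x(y)}{\psi_x(x)}\,|\nabla u|(xy)^2 .
\]
It takes values in $[0,1]$. By \eqref{coherent}, for $x\in B_{R_*}(o)$,
\begin{equation}\label{Vu}
\tfrac12V_u(x)\psi(x)^2\le\sum_{e\ni x}w|\nabla u|^2\le2V_u(x)\psi(x)^2 .
\end{equation}

\begin{proposition}\label{sweep}
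There are absolute constants $K$, $\delta$ and $C_*\ge1$ for which the following holds, whatever $\eps$ and $R_*$ are. For every sparse field $u$ of finite radius there is a sparse field $u'$ of finite radius such that every test function $f$ satisfies
\[
\sum_xV_{u'}f^2\le\frac12\sum_x(V_u+\eps)f^2+C_*\cQ(f).
\]
\end{proposition}

\begin{proof}
Take the cells of Proposition \ref{cells} for $V=V_u+\eps$. For a cell $U$, let $E_U$ be the set of edges that meet $U$ and no other cell. Let $Z_U$ consist of $z_U$ and the atoms of the measures $u(x)$, $x\in U$.

Outside the cells put $u'=u$. On a cell $U$ with center $z$, let $u'$ minimize
\[
\sum_{xy\in E_U}W(x,y)\psi_z(x)\psi_z(y)\,|\nabla u'|(xy)^2
\]
among all maps from $U$ to the probability measures on $Z_U$ with at most three atoms. The problems for different cells do not interact. Each asks for the minimum of a continuous function on a compact subset of a Euclidean space, with Borel data. So the minimizers can be chosen in a Borel way \cite[Theorem 18.18]{Kechris95}. The radius of $u'$ exceeds that of $u$ by at most $2(R+r)$.

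Fix a test function, and let $s$ be given by Proposition \ref{cells}. On $B_{R_*+1}(o)$ define
\[
m(x)=(1-s(x))u(x)+s(x)\one_{\{z_U\}}\qquad\text{for }x\in U,
\]
and $m(x)=u(x)$ outside the cells. If $xy$ does not join two different cells, then
\begin{equation}\label{model}
|\nabla m|(xy)\le(1-s(x))\,|\nabla u|(xy)+|\nabla s|(xy),
\end{equation}
where $x$ may be either endpoint. We claim that, for an absolute constant $C_2\ge1$ independent of $K$ and $\delta$, every cell satisfies
\begin{equation}\label{comparison}
\sum_{e\in E_U}w\hat g^2|\nabla u'|^2\le C_2\sum_{e\in E_U}w\bigl(\hat g^2|\nabla m|^2+|\nabla g|^2\bigr).
\end{equation}

To prove this we may assume that $\hat g>0$ somewhere on $E_U$, so that $z_U\in B_L(o)$. Put $C_1=6C_0$ and $\beta=1/(6C_1)$. For $t>0$ let
\[
\eta_t=\min\Bigl\{1,\frac{(g-t)_+}{\beta t}\Bigr\},\qquad v=(1-\eta_t)u'+\eta_tm .
\]
Each $v(x)$ has at most seven atoms, and these lie in $Z_U$ if $x\in U$. Moreover $v=u'$ outside the cells and wherever $g\le t$. Apply Lemma \ref{retraction} to the set of all atoms that occur at points of $U$ or at their neighbors. Then $\rho\circ v$ is a competitor in the problem for $U$, and it agrees with $u'$ on every edge with $\hat g\le t$. Use minimality, take expectations and change the base point. This gives
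\[
\sum_{e\in E_U,\ \hat g>t}w|\nabla u'|^2\le2C_0\sum_{e\in E_U,\ \hat g>t}w|\nabla v|^2 .
\]
Let $\check g(e)$ be the smaller of the two values of $g$ on $e$. If $\check g(e)\ge(1+\beta)t$, then $\eta_t=1$ at both ends of $e$. So
\[
|\nabla v|\le\one_{\{\check g<(1+\beta)t\}}|\nabla u'|+|\nabla m|+|\nabla\eta_t|,
\]
and therefore
\begin{equation}\label{level}
\sum_{e\in E_U,\ \hat g>t}w|\nabla u'|^2\le C_1\sum_{e\in E_U,\ \hat g>t}w\Bigl(\one_{\{\check g<(1+\beta)t\}}|\nabla u'|^2+|\nabla m|^2+|\nabla\eta_t|^2\Bigr).
\end{equation}

We integrate \eqref{level} against $2t\,dt$. For the first term on the right,
\[
\int_{\check g/(1+\beta)}^{\hat g}2t\,dt\le2\hat g|\nabla g|+2\beta\hat g^2\le3\beta\hat g^2+|\nabla g|^2/\beta .
\]
For the last term,
\[
\int_0^{\hat g}|\nabla\eta_t|^2\,2t\,dt\le4|\nabla g|^2/\beta^2 .
\]
Indeed, if $\check g\le\hat g/2$, the integral is at most $\hat g^2\le4|\nabla g|^2$. Otherwise the integrand vanishes for $t\le\hat g/4$, and on the remaining interval we use $|\nabla\eta_t|\le|\nabla g|/(\beta t)$. Since $|\nabla u'|\le1$ and $3\beta C_1=1/2$, we obtain
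\[
\frac12\sum_{e\in E_U}w\hat g^2|\nabla u'|^2\le C_1\sum_{e\in E_U}w\bigl(\hat g^2|\nabla m|^2+5\beta^{-2}|\nabla g|^2\bigr).
\]
This proves \eqref{comparison}.

The sets $E_U$ are disjoint. On an edge that meets no cell we have $|\nabla u'|=|\nabla m|$, and on an edge that joins two cells we have $|\nabla u'|^2\le\chi$. Sum \eqref{comparison} over the cells and apply \eqref{model}, taking for $x$ the endpoint where $g$ is larger. With \eqref{ground} and \eqref{Vu} this yields
\begin{align*}
\sum_xV_{u'}f^2&\le4\sum_ew\hat g^2|\nabla u'|^2\\
&\le4C_2\Bigl(4\sum_xVf^2(1-s)+2\sum_ew\hat g^2\bigl(|\nabla s|^2+\chi\bigr)+\cQ\Bigr).
\end{align*}
By \eqref{cell1} and \eqref{cell2}, the last expression is at most
\[
C_2(480\delta+3200/K)\sum_xVf^2+C_*\cQ,
\]
where $C_*$ depends only on $K$ and $\delta$. Choose $K$ and $\delta$ so that the first coefficient is at most $1/2$.
\end{proof}

\begin{corollary}[Hardy inequality]\label{hardy}
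There is a sparse field $u$ of finite radius such that every test function $f$ satisfies
\[
\sum_x\sum_{y\sim x}W(x,y)\,|\nabla u|(xy)^2f(x)f(y)\le4C_*\cQ(f)+4\eps\|f\|_2^2 .
\]
\end{corollary}

\begin{proof}
Start from the field $x\mapsto\one_{\{x\}}$ and apply Proposition \ref{sweep} $j$ times. By induction, the resulting field $u$ satisfies
\[
\sum_xV_uf^2\le(2^{-j}+\eps)\|f\|_2^2+2C_*\cQ(f).
\]
Take $2^{-j}\le\eps$. By $2g(x)g(y)\le g(x)^2+g(y)^2$ and \eqref{Vu}, the double sum in the statement is at most $2\sum_xV_uf^2$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{secmain}

Put $\lambda=1/(4C_*)$. The point of the next proposition is that $\lambda$ depends on neither $W$ nor $\eps$.

\begin{proposition}\label{norm}
Let $G$ be uniformly Borel amenable, and let $W$ be a symmetric Borel function on its edges with $\inf W>0$ and $\|W\|<1$. For every $0<\eps<1$ there is a sparse field $u$ of finite radius such that the weights $W'(e)=W(e)(1+\lambda|\nabla u|(e)^2)$ satisfy
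\[
\|W'\|\le\frac{1+\eps}{1-\eps}.
\]
\end{proposition}

\begin{proof}
Take a field $p_*$ of variation at most $\eps$ and of finite radius $R_*$. Let $u$ be given by Corollary \ref{hardy} for these $\eps$ and $R_*$. Every test function satisfies
\[
\langle W'f,f\rangle\le\langle Wf,f\rangle+\cQ(f)+\eps\|f\|_2^2=(1+\eps)\|f\|_2^2 .
\]
Now let $f\ge0$ be any finitely supported function. The functions $f_o=f\sqrt{p_*(\cdot,o)}$ are test functions, and $\sum_o\|f_o\|_2^2=\|f\|_2^2$. For every edge $xy$ we have $\sum_o\sqrt{p_*(x,o)p_*(y,o)}\ge1-\eps$. Hence
\[
(1-\eps)\langle W'f,f\rangle\le\sum_o\langle W'f_o,f_o\rangle\le(1+\eps)\|f\|_2^2 .
\]
Since $W'$ is symmetric and has non-negative entries, this bounds its norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a)$\Rightarrow$(b). Let $W_0=1/(2d)$ on every edge, so that $\|W_0\|\le1/2$. Suppose that $W_{n-1}\ge W_0$ and $\|W_{n-1}\|<\alpha<1$. Apply Proposition \ref{norm} to $W_{n-1}/\alpha$, with $\eps$ so small that $\alpha(1+\eps)<1-\eps$. We get a sparse field $u_n$ of finite radius for which the weights
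\[
W_n(e)=W_{n-1}(e)\bigl(1+\lambda|\nabla u_n|(e)^2\bigr)
\]
again satisfy $\|W_n\|<1$. Every entry of every $W_n$ is then less than $1$, so on each edge
\[
\prod_{n\ge1}\bigl(1+\lambda|\nabla u_n|^2\bigr)\le2d .
\]
We have $\log(1+t)\ge t/2$ on $[0,1]$, and $\|u_n(x)-u_n(y)\|_1\le6|\nabla u_n|(xy)$. So (b) holds with $C=72/\lambda$.

\smallskip
(b)$\Rightarrow$(c). List the atoms of $u_n(x)$ by decreasing mass, breaking ties by a Borel linear order of $X$. Let $A_n^j(x)$ be the set of the first $j$ atoms, or of all atoms if there are fewer than $j$. The fibers of $A_n^j$ form a Borel tiling $\cT_n^j$, because $u_n$ has finite radius.

Let $a_1\ge a_2\ge a_3\ge a_4=0$ be the masses of $u_n(x)$, padded with zeros. Since $\sum_{j\le3}j(a_j-a_{j+1})=1$, some $j$ has $a_j-a_{j+1}\ge1/6$. For this $j$ we have $A_n^j(y)=A_n^j(x)$ whenever $\|u_n(x)-u_n(y)\|_1<1/6$. For $y\in B_r(x)$, the triangle inequality gives
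\[
\sum_n\|u_n(x)-u_n(y)\|_1^2\le r^2C\log(2d).
\]
So any integer $M_r\ge36r^2(d+1)^rC\log(2d)$ satisfies Definition \ref{def3}.

\smallskip
(c)$\Rightarrow$(a). Fix $r$. Let $\ell_n^j(x)$ be the largest integer $t\le r$ such that $B_t(x)$ lies in a tile of $\cT_n^j$. Let $z_n^j(x)$ be the least point of that tile. Put
\[
v(x)=\sum_{n=1}^{2M_r}\sum_{j=1}^3\ell_n^j(x)\one_{\{z_n^j(x)\}} .
\]
Then $\|v(x)\|_1\ge rM_r$. If $x\sim y$, then $\ell_n^j(x)$ and $\ell_n^j(y)$ differ by at most $1$, and both vanish if $x$ and $y$ lie in different tiles. Hence $\|v(x)-v(y)\|_1\le6M_r$. The field $v(x)/\|v(x)\|_1$ thus has finite radius and variation at most $12/r$.
\end{proof}

\begin{remark}\label{componentwise}
Call a bounded-degree Borel graph \textbf{componentwise uniformly amenable} if it has fields of arbitrarily small variation whose radius is finite on each component. For such graphs (b) still holds, with fields $u_n$ whose radius is finite on each component.

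Indeed, the proof of Proposition \ref{norm} uses amenability only to choose three fields in succession: $p_*$, the field $p$ of Section \ref{seccells}, and the field in Lemma \ref{weights}. After each choice, split $X$ into countably many invariant Borel sets on which the chosen field has finite radius, and continue on each set separately. The bound on $\|W'\|$ is the same on all these sets, so it holds on $X$.
\end{remark}

\section{The proofs of Theorems \ref{bounded}, \ref{dominating} and \ref{submeasure}}\label{secbounded}

We use two facts from \cite[Proposition 1.3]{JKL}. First, a countable Borel equivalence relation is hyperfinite if each of its classes contains only finitely many classes of a fixed hyperfinite subrelation. Second, if it is hyperfinite on a Borel set, then it is hyperfinite on the saturation of that set.

The next proof follows the finite index argument of \cite{JKL,CJMST}, with Theorem \ref{main} in place of a bound on the dimension. Theorem \ref{dominating} is the case of a constant map $h$.

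\begin{proposition}\label{index}
Let $G$ be componentwise uniformly amenable. There is a Borel map $\phi:X\to\N^\N$ such that, for every Borel $h:X\to\N^\N$, the relation
\[
\cE^h=\{(x,y)\in\cE_G:h(x)=h(y)\}
\]
is hyperfinite on the $\cE^h$-saturation of the set of points $x$ with $\phi(x)(k)\le h(x)(k)$ for infinitely many $k$.
\end{proposition}

\begin{proof}
Take $u_n$ as in Remark \ref{componentwise}, and let $R_n(x)$ be its radius on the component of $x$. Let $\phi(x)(k)$ be the least $N\ge1$ such that
\[
\|u_n(x)-u_n(y)\|_1<1/3\qquad\text{for all }n\ge N\text{ and }y\in B_k(x).
\]
This number is finite and nondecreasing in $k$. Let $t_n(y)$ be a Borel choice of an atom of $u_n(y)$ of mass at least $1/3$. If $n\ge\phi(x)(k)$ and $y\in B_k(x)$, then $t_n(y)$ is an atom of $u_n(x)$. Thus
\begin{equation}\label{three}
|t_n(B_k(x))|\le3\qquad\text{for }n\ge\phi(x)(k).
\end{equation}

Given $h$, define $\cE^h$-invariant Borel functions by $k_0=1$, $k_1=2$ and
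\[
n_j(x)=1+\max_{k\le2k_{j+1}(x)}h(x)(k),\qquad k_{j+2}(x)=k_{j+1}(x)+R_{n_j(x)}(x)+1 .
\]
Let $\sigma_0=\sigma_1$ be the identity, and put $\sigma_{j+2}(x)=t_{n_j(x)}(\sigma_j(x))$. By induction, $d_G(x,\sigma_j(x))\le k_j(x)$. The relations
\[
\cF_j=\{(x,y)\in\cE^h:\sigma_j(x)=\sigma_j(y)\}
\]
therefore have finite classes, and $\cF_j\subseteq\cF_{j+2}$. So $\cF^i=\bigcup_j\cF_{2j+i}$ is hyperfinite for $i=0,1$.

Suppose that $\phi(x)(k)\le h(x)(k)$ for some $k$ with $2k_j\le k\le2k_{j+1}$. Then $\phi(x)(2k_j)\le n_j$. The map $\sigma_j$ sends $B_{k_j}(x)\cap[x]_{\cE^h}$ into $B_{2k_j}(x)$. By \eqref{three}, the former set meets at most three classes of $\cF_{j+2}$. If this happens for infinitely many $k$, then it happens for infinitely many $j$ of some parity $i$. In that case $[x]_{\cE^h}$ contains at most three classes of $\cF^i$.

For each $i$, the $\cE^h$-classes with this last property form a Borel set, on which $\cE^h$ is hyperfinite by the first fact above. Hence $\cE^h$ is hyperfinite on the union of these two invariant sets.
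\end{proof}

In the next two lemmas we write $\cE$ as the union of the graphs of Borel involutions $\gamma_1,\gamma_2,\dots$, as we may by \cite{FM}. The first lemma is the argument of Boykin and Jackson \cite{BJ}. The second is a variant of the observation in \cite{NV} that amenable Borel bounded relations are hyper-u-amenable. We include the proofs because we need versions for subsets, and a bound on the radius.

\begin{lemma}\label{union}
Let $\cE$ be the union of an increasing sequence of hyperfinite relations $\cE_n$. There is a Borel map $\phi:X\to\N^\N$ such that $\cE$ is hyperfinite on every Borel set on which $\phi$ has a bound.
\end{lemma}

\begin{proof}
Write $\cE_n$ as an increasing union of finite Borel relations $\cF_{n,m}$. Let $\phi(x)(n)$ be the least $m$ such that $\cF_{n,m}$ contains all those pairs $(x,\gamma_ix)$, $i\le n$, that lie in $\cE_n$. Given a bound $b$ on $Y$, let $\cF_n'$ consist of the pairs $(x,y)\in Y^2$ with $b(x)(n)=b(y)(n)$ and $(x,y)\in\cF_{n,b(x)(n)}$. These are finite Borel equivalence relations, and each pair of $\cE|_Y$ lies in all but finitely many of them. So $\cE|_Y=\bigcup_N\bigcap_{n\ge N}\cF_n'$ is hyperfinite.
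\end{proof}

\begin{lemma}\label{reduction}
Let $\cE$ be Borel amenable. There is a Borel map $\phi:X\to\N^\N$ such that, if $\phi$ has a bound on $Y$, then $\cE|_Y=\bigcup_N\cE_{H_N}$ for an increasing sequence of componentwise uniformly amenable graphs $H_N$ on $Y$.
\end{lemma}

\begin{proof}
Let the fields $p_n$ witness amenability. After truncating and normalizing, we may assume that each $p_n(x)$ has finite support. For $k\ge1$, let $\phi(x)(k)$ be the least $m\ge k$ such that
\begin{itemize}
\item $\|p_n(x)-p_n(\gamma_ix)\|_1\le1/k$ for all $n\ge m$ and $i\le k$;
\item all atoms of $p_k(x)$ are among $\gamma_1x,\dots,\gamma_mx$.
\end{itemize}
Put $\phi(x)(0)=0$, and let $b$ be a bound on $Y$. Join distinct points $x,y\in Y$ in $H_N$ if $y=\gamma_ix$ for some $i\le N$, and
\[
b(x)(k)=b(y)(k)\ge\max\{\phi(x)(k),\phi(y)(k)\}\qquad\text{for all }k\ge N.
\]
These graphs increase, $H_N$ has degrees at most $N$, and any two distinct equivalent points of $Y$ are eventually adjacent.

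Fix $k\ge N$. We construct a field for $H_N$ of variation at most $1/k$. At isolated points take point masses. On any other component, $n=b(x)(k)$ and $\ell=b(x)(n)$ are constant, since $n\ge k$. There $p_n$ varies by at most $1/k$ along edges. Also, each $z\in X$ is an atom of $p_n(x)$ for at most $\ell$ points $x$ of the component, since these are among $\gamma_1z,\dots,\gamma_\ell z$.

Consider the subgraph of $H_N$ induced on those points. Move the mass $p_n(x,z)$ to the least point of the component of $x$ in this subgraph. Doing so for all $z$ gives a field of radius at most $\ell$ on the component. If $z$ is an atom at both ends of an edge, both masses move to the same point. So the variation does not increase.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Suppose that $\cE$ is the increasing union of finite Borel relations $\cF_k$. The uniform measures on the $\cF_k$-classes witness amenability. For any Borel $\phi$, the formula $b(x)(k)=\max\{\phi(y)(k):(x,y)\in\cF_k\}$ defines a bound.

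Conversely, let $\cE$ be Borel amenable and Borel bounded. Every Borel subrelation of $\cE$ is then Borel bounded too. By Lemmas \ref{reduction} and \ref{union}, it is enough to show that $\cE_H$ is hyperfinite whenever $H\subseteq\cE$ is componentwise uniformly amenable.

Let $\phi$ be the map of Proposition \ref{index} for $H$, and let $b$ be a bound for it. Let $h_N(x)$ be $b(x)$ with its first $N$ entries replaced by zeros. By Proposition \ref{index}, each $\cE^{h_N}$ is hyperfinite on all of $X$. These relations increase to $\cE_H$, so $\cE_H$ is hyperfinite by Lemma \ref{union}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{submeasure}]
Given a Borel map $\phi$ into $\N^\N$, continuity of $\nu$ lets us choose $h(k)$ with $\nu\{x:\phi(x)(k)>h(k)\}\le2^{-k}$. A Maharam submeasure is countably subadditive. So, as in the Borel--Cantelli lemma, the constant $h$ is a bound for $\phi$ off a null set.

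We apply this three times. By Lemma \ref{reduction}, on a conull Borel set $\cE$ is an increasing union of relations $\cE_{H_N}$ with $H_N$ componentwise uniformly amenable. By Proposition \ref{index}, all the $\cE_{H_N}$ are hyperfinite on a common conull Borel set. By Lemma \ref{union}, $\cE$ is hyperfinite on a conull Borel subset of that set. Its saturation is the required invariant set.
\end{proof}

\section{Questions and some remarks}\label{secquestions}

By Theorem \ref{bounded}, the next question is equivalent to Conjecture \ref{conj} for uniformly Borel amenable graphs.

\begin{question}
Is $\cE_G$ Borel bounded whenever $G$ is uniformly Borel amenable?
\end{question}

Theorem \ref{main} bounds the \emph{number} of exceptional indices of a ball in terms of its radius. It does not bound the \emph{last} exceptional index, and that is the quantity used in Proposition \ref{index}.

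\begin{question}
Does Theorem \ref{main} hold with two atoms and two tilings?
\end{question}

With two atoms, the tail estimate in Lemma \ref{retraction} becomes $\mathbb P(\gamma\le t)=O(t^2)$, which just fails to bound $\mathbb E\gamma^{-2}$. This parallels the fact that the classical Hardy inequality holds in $\R^3$ and fails in $\R^2$.

Finally, Conjecture \ref{conj} would imply that amenability can always be witnessed by point masses. This suggests an intermediate problem, which Theorem \ref{main} solves in the uniform case.

\begin{question}
Is the amenability of every Borel amenable relation witnessed by a sequence of sparse fields?
\end{question}

\end{document}
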